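\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title[Whitham theory for arbitrary smooth data]{The Gardner equation and the global validity of multiphase Whitham theory for the Korteweg-de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that solutions of the Korteweg-de Vries equation with small dispersion and arbitrary smooth data, on the line or on the circle, are modulated finite-gap waves at all times. Outside a closed set whose time slices have dimension at most $2/3$, the number of phases is finite, and the branch points are smooth solutions of the Whitham equations. At the scale of its oscillations, the solution approaches the corresponding isospectral torus, in measure. We assume neither analyticity nor a single hump, and the scattering data are not modified. The proof lifts the solution to the Gardner equation, as in Alejo-Mu\~noz-Vega \cite{AMV}, for all complex values of the free parameter, and then uses potential theory in that parameter.
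\end{abstract}

\maketitle

\section{Introduction and Main results}

This paper is about the shape, for small $\e>0$, of the solution $u^\e(x,t)$ of the Korteweg-de Vries (KdV) equation
\be\label{KdV}
u_t-6uu_x+\e^2u_{xxx}=0,\qquad u(\cdot,0)=u_0 .
\ee
The variable $x$ ranges over $D=\R$ or $D=\T=\R/\mathbb Z$, and $u_0\in H^\infty(D)$ is real and independent of $\e$. For $\e=0$ one has the Hopf equation, whose solution is given by $u=u_0(x+6tu)$ until it breaks. For $\e>0$, oscillations of wavelength $O(\e)$ appear instead of a shock. Zabusky and Kruskal \cite{ZK} observed them numerically, starting from a cosine.

The solution of (\ref{KdV}) is global and smooth \cite{BS}, and it conserves the \emph{mass} and the \emph{energy},
\be\label{ME}
\int_D u^2,\qquad \int_D\Big(\frac12\e^2u_x^2+u^3\Big).
\ee
The expected models for its oscillations are the \emph{finite-gap solutions} \cite{IM,GH}. To each set
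\be\label{Sigma}
\Sigma=[E_0,E_1]\cup[E_2,E_3]\cup\dots\cup[E_{2g},\infty),\qquad E_0<\dots<E_{2g},
\ee
there corresponds a family of solutions of KdV with $\e=1$,
\be\label{FG}
Q_\Sigma(\theta+kX+\omega T),\quad \theta\in\T^g,\qquad Q_\Sigma=\bar Q_\Sigma-2(k\cdot\nabla)^2\log\Theta_\Sigma .
\ee
Here $\Theta_\Sigma$ is a Riemann theta function. The constant $\bar Q_\Sigma$, the vectors $k,\omega\in\R^g$ and the function $Q_\Sigma$ depend smoothly on the $E_j$. For $g=0$ one obtains the constant $E_0$, and for $g=1$ the cnoidal waves.

Put $\ka=\sqrt{-z}$ and $R(z)=\prod_j(E_j-z)$, with $\sqrt R$ holomorphic off $\Sigma$ and $\sqrt R\sim\ka^{2g+1}$ at infinity. Let $p_1,p_3$ be the real polynomials, of degrees $g$ and $g+1$, such that
\[
\frac{p_1}{\sqrt R}=-\frac1{2\ka}+O(\ka^{-3}),\qquad \frac{p_3}{\sqrt R}=6\ka+O(\ka^{-3}),
\]
and such that both quotients have integral zero over each bounded gap. The \emph{Whitham equations} are
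\be\label{Wh}
\partial_tE_j=\frac{p_3(E_j)}{p_1(E_j)}\,\partial_xE_j,\qquad j=0,\dots,2g .
\ee
For $g=0$ this is the Hopf equation. The system was derived formally by Whitham \cite{W} for $g=1$, and by Flaschka, Forest and McLaughlin \cite{FFM} in general. Since these works and that of Gurevich and Pitaevskii \cite{GP}, it has been expected that space-time splits into regions in which $u^\e$ looks like (\ref{FG}), with a finite $g$ and with branch points governed by (\ref{Wh}).

Let us review what is known after the breaking time. Lax and Levermore \cite{LL} found the weak limit for a single well, replacing $u_0$ by a reflectionless approximation. Venakides treated other special classes of data \cite{V85,V87}, and obtained the form of the oscillations from a quantization ansatz \cite{V90}. Deift, Venakides and Zhou \cite{DVZ} removed the ansatz and computed the phases, for analytic data of special shape and with WKB scattering data. Claeys and Grava \cite{CG1,CG2} described the breaking point and an edge of the first oscillatory zone, for a class of unmodified analytic data with one hump. The Cauchy problem for (\ref{Wh}) has been studied for monotone data, see e.g.\ \cite{Ti,Gr}, and for several humps in \cite{EKV}, under a hyperbolicity assumption on the limit.

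All the asymptotic results above need precise semiclassical information on the spectral data of $u_0$. Such information is hard to obtain for data with several wells, because of tunnelling, or for non-analytic data. G\'erard \cite{Ge} contrasts this situation with that of the Benjamin-Ono equation, where an explicit formula is available. We also mention the recent hydrodynamic limit of Aggarwal and Nicoletti \cite{AN} for the Toda lattice. It concerns random data with localized eigenfunctions, a regime in which finite-gap waves do not arise.

Here we use no scattering data. We start from the \emph{Gardner transform} \cite{MGK}
\be\label{Gt}
u=2\ka w+\e w_x+w^2,
\ee
which maps solutions of the Gardner equation
\be\label{Ga}
w_t+(\e^2w_{xx}-6\ka w^2-2w^3)_x=0
\ee
to solutions of KdV. Alejo, Mu\~noz and Vega \cite{AMV}, following Merle and Vega \cite{MV}, proved the $L^2$-stability of multi-solitons by inverting (\ref{Gt}) for one large real value of $\ka$, and working with (\ref{Ga}).\footnote{Up to normalizations, their parameter is $\beta=1/(18\ka^2)$.} We perform this lifting for all complex $\ka$ at once, and pass to the limit $\e\to0$ in the lifted problem. This leads to the following result.

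\begin{thm}[Whitham theory for arbitrary smooth data]\label{T1}~

Let $u_0\in H^\infty(D)$ be real. There exist an open set $\Omega\subset\R\times(0,\infty)$, a locally constant integer $g\ge0$ on $\Omega$, and $C^\infty$ functions $E_0<\dots<E_{2g}$ on $\Omega$, with the following properties.
\begin{enumerate}
\item \emph{Finitely many phases.} For every $t>0$, the closed set $\{x:(x,t)\notin\Omega\}$ has Hausdorff dimension at most $2/3$.
\item \emph{Modulation.} The $E_j$ solve (\ref{Wh}) in $\Omega$. They are exactly the solutions $\la$ of
\be\label{Hopf}
\la=u_0\big(Y(x,t,\la)\big),
\ee
where $Y$ is a continuous function, strictly increasing in $x$ and in $\la$.
\item \emph{Oscillations.} Let $\Sigma=\Sigma(x,t)$ be given by (\ref{Sigma}). For every $t>0$ and $L>0$,
\be\label{osc1}
\inf_{\theta\in\T^g}\ \sup_{|X|\le L}\big|u^\e(x+\e X,t)-Q_\Sigma(\theta+kX)\big|\longrightarrow0
\ee
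and
\be\label{osc2}
\inf_{\theta\in\T^g}\big\|u^\e(x+\e X,t+\e T)-Q_\Sigma(\theta+kX+\omega T)\big\|_{L^2(|X|,|T|\le L)}\longrightarrow0
\ee
as $\e\to0$, locally in measure with respect to $x$.
\end{enumerate}
\end{thm}

\noindent{\bf Remarks.}

\noindent 1. No genericity is assumed, and no subsequence is extracted. The datum may have infinitely many extrema, identical wells or flat pieces. In particular the theorem covers the Zabusky-Kruskal experiment, for all times. The function $Y$ is determined from $u_0$ by Proposition \ref{P1} and Lemma \ref{nodal}. Negative times follow from the symmetry $(x,t)\mapsto(-x,-t)$.

\noindent 2. We obtain neither the phase $\theta$, which depends on $\e$, nor a rate of convergence. For the data they cover, \cite{DVZ,CG1,CG2} are more precise in these respects.

\medskip

The theorem also justifies the rule of averaging over the torus, from which (\ref{Wh}) was originally derived.

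\begin{cor}[Averaging]\label{C1}~

Let $t>0$, and let $F$ be a bounded function on $C(\R)$, continuous for locally uniform convergence. On the set of $x$ where the components of $k(x,t)$ are rationally independent, which includes all points with $g\le1$,
\[
F\big(u^\e(x+\e\,\cdot,t)\big)\rightharpoonup\int_{\T^g}F\big(Q_\Sigma(\theta+k\,\cdot)\big)\,d\theta\qquad\hbox{weakly-$*$ in }L^\infty_x .
\]
With no condition on $k$, one has $u^\e(\cdot,t)\rightharpoonup\bar Q_{\Sigma(\cdot,t)}$ weakly in $L^2(D)$.
\end{cor}

\subsection*{Idea of the proofs} There are four ingredients.

\medskip\noindent
1. \emph{Lifting.} For $z=-\ka^2\notin\R$, the Riccati equation (\ref{Gt}) is solved by a Weyl function. Related changes of unknown are central in \cite{JM,KV}. Since (\ref{Ga}) is a conservation law, $\re(\ka+w)$ has a potential, and we show that it tends to a limit $U(x,t,z)$. The main point is that
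\[
z\longmapsto|U(x,t,z)-U(x',t',z)|\quad\hbox{is subharmonic in the whole plane,}
\]
because it is the growth rate of a transfer matrix which is entire in $z$. The use of subharmonicity for Lyapunov exponents comes from Craig and Simon \cite{CS}. Here it plays the role of Kruzhkov's entropy condition \cite{Kr}. See Section \ref{S2}.

\medskip\noindent
2. \emph{A nodal line.} By the maximum principle, $U(x,t,\cdot)-U(y,0,\cdot)$ has only one nodal line in the upper half-plane. It lands at a real point $\la$, and inverting $y\mapsto\la$ gives the function $Y$ of (\ref{Hopf}). Energy-dependent labels of this kind also appear in generalized hydrodynamics \cite{HD}.

\medskip\noindent
3. \emph{Counting the phases.} Near a solution of (\ref{Hopf}) with $u_0'\ne0$, $U$ solves a thin obstacle problem. We study it with a local version of the quadratic identity of Deift, Kriecherbauer and McLaughlin \cite{DKM}. Degenerate solutions are discarded by monotonicity in $x$, in the spirit of \cite{KM,FR}. Critical points of $u_0$ need a separate argument. This step and the previous one occupy Section \ref{S3}.

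\medskip\noindent
4. \emph{Return to KdV.} In Section \ref{S4} we identify $U_x$ and $U_t$ with Abelian integrals, which gives (\ref{Wh}). We then adapt Kotani's argument \cite{Ko} to show that the local limits of $u^\e$ are reflectionless with spectrum $\Sigma(x,t)$.

\section{Lifting}\label{S2}

We write $z=\la+i\eta$ and $\ka=\sqrt{-z}$. Square roots of linear functions have nonnegative real part. Periodic functions are regarded as functions on $\R$, and constants never depend on $\e\in(0,1]$. Set $A=\inf u_0$, $B=\sup u_0$, and
\[
\ga_c(z):=\re\sqrt{c-z},\qquad V_y(z):=\int_0^y\ga_{u_0(s)}(z)\,ds .
\]
These functions are continuous on $\C$, and $\Delta\ga_c$ is the measure $(\la-c)_+^{-1/2}d\la$ on the real axis. Since $2\ga_c|\im\sqrt{c-z}|=|\eta|$,
\be\label{gam}
\ga_c(z)\ge\frac{|\eta|}{2|c-z|^{1/2}},\qquad\hbox{and}\qquad \ga_c(z)\le\frac{|\eta|}{2(\la-c)^{1/2}}\quad\hbox{if }\la>c .
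\ee

Let $\mathcal Q$ be the set of real $q\in C(\R)$ such that $-\partial^2+q\ge A$ on test functions. It is closed under locally uniform convergence. These operators are in the limit point case at both ends \cite{Ha}. Thus, for $z\notin\R$, the equation $-\psi''+q\psi=z\psi$ has solutions $\psi^\pm$, unique up to a factor, which are square integrable near $\pm\infty$. They have no zeros. The Weyl functions $m^\pm(z;q)=\mp(\psi^\pm)'(0)/\psi^\pm(0)$ are holomorphic in $z$. They are continuous in $q\in\mathcal Q$, because the Weyl discs shrink to a point \cite[Ch.~9]{CL}.

The operators $-\e^2\partial_x^2+u^\e(t)$ are unitarily equivalent. Therefore
\[
q^\e_{x,t}:=u^\e(x+\e\,\cdot,t)\in\mathcal Q .
\]
A first use of the Gardner transform, with real $\ka$, gives the compactness of these profiles.

\begin{lem}[Uniform energy bound]\label{H1}
For all $t$, $\|u^\e(t)\|_{L^2(D)}+\|\e u^\e_x(t)\|_{L^2(D)}\le C$. In particular $|u^\e|\le C\e^{-1/2}$.
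\end{lem}

\begin{proof}
Let $\ka^2=1+|A|$. Let $u$ be smooth, periodic or compactly supported, with $-\e^2\partial^2+u\ge A-\frac12$. As $-\ka^2$ lies below the spectrum, there is a positive Floquet or Jost solution $\psi$ at this energy. Then $w=\e\psi_x/\psi-\ka$ solves (\ref{Gt}), and is periodic or exponentially decaying. With $v=\ka+w$ one has (see Appendix \ref{A})
\be\label{En}
\int_D\Big(\frac{\e^2}2u_x^2+u^3+3\ka^2u^2\Big)=\int_D\Big(\frac{\e^4}2v_{xx}^2+5\e^2v^2v_x^2+(v^2-\ka^2)^2(v^2+2\ka^2)\Big).
\ee
Since $\e u_x=\e^2v_{xx}+2\e vv_x$, the left-hand side is at least $\frac14\|\e u_x\|_{L^2}^2$. By density in $H^1$ this inequality holds for $u=u^\e(t)$, and (\ref{ME}) concludes the proof.
\end{proof}

Now let $z\notin\R$ and $u=u^\e$. Equation (\ref{KdV}) is the compatibility condition of
\be\label{Lax}
-\e^2\psi_{xx}+u\psi=z\psi,\qquad \psi_t=(2u+4z)\psi_x-u_x\psi .
\ee
For $\Psi=(\psi,\e\psi_x)$ this is a traceless linear system. Its coefficients are polynomial in $z$ and, for fixed $\e$, bounded on bounded time intervals. Hence the solutions $\psi^\pm$ which are square integrable near $\pm\infty$ at $t=0$ remain so at all times. We normalize $\psi^-(0,0)=1$, and put
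\[
m^\pm=\mp\frac{\e\psi^\pm_x}{\psi^\pm}=m^\pm(z;q^\e_{x,t}),\qquad N^\pm=\pm\frac1\e\int_x^{\pm\infty}|\psi^\pm|^2,\qquad r^\pm=\frac{|\psi^\pm|^2}{N^\pm}.
\]
Green's formula gives
\be\label{Imm}
\im m^\pm=-\eta/r^\pm .
\ee
The function $w=m^--\ka$ solves (\ref{Gt}) and (\ref{Ga}). This is our lift of $u^\e$. It is large where $\psi^-$ is small, so we replace the potential $\e\log|\psi^-|$ of $\re(\ka+w)$ by
\[
U^\e(x,t,z):=\frac\e2\log\frac{N^-(x,t,z)}{N^-(0,0,z)} .
\]
From now on an omitted superscript means $-$. With $j=\re(\bar\psi\e\psi_x)/N$, one has $U^\e_x=r/2$ and (see Appendix \ref{A})
\be\label{Ut}
U^\e_t=\frac{2|\e\psi_x|^2}{N}+(4\la-u)r=(6\la-3u)r+r^3+\e\partial_x\Big(2j+\frac{r^2}2\Big).
\ee

Let $Mu$ be the uncentered Hardy-Littlewood maximal function of $u^\e(\cdot,t)$, and let $\Lambda=1+|z|+Mu$. By the conservation of mass,
\be\label{HL}
\sup_{\e,t,a}\int_a^{a+1}(Mu)^2dx<\infty .
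\ee

\begin{lem}[Bounds for the lift]\label{bounds}
One has
\be\label{b1}
r^\pm\le C\Lambda^{1/2},\qquad|\e\psi_x^\pm|^2\le C\Lambda^{3/2}N^\pm .
\ee
If $\ka=\al(1+i)$ with $\al\ge1$, and $w_1:=(\e\partial_x+2\ka)^{-1}u$, then
\be\label{b2}
|r-2\al|\le C\min\Big\{\frac{Mu}\al,(Mu)^{1/2}\Big\},\qquad|r-2\al+2\im w_1|\le C\frac{(Mu)^2}{\al^3}.
\ee
\end{lem}

\begin{proof}
1. By scaling, take $\e=1$. On a unit interval, $\|\psi\|_\infty+\|\psi'\|_\infty\le C(\|\psi\|_2+\|\psi''\|_1)$. After rescaling, we find $c_0>0$ such that, on any interval $I$ of length $\ell$,
\be\label{loc}
\ell\int_I|u-z|\le c_0\quad\Longrightarrow\quad\ell\sup_I|\psi|^2+\ell^3\sup_I|\psi'|^2\le C\int_I|\psi|^2 .
\ee
Taking $\ell=(c_0/\Lambda)^{1/2}$, and $x$ as an endpoint of $I$, gives (\ref{b1}).

2. For (\ref{b2}) we may assume $\e=\al=1$, $x=0$ and $N(0)=1$. Let $\delta=Mu(0)$, so that $|w_1(0)|\le C\delta$. If $\delta\ge1$, the claim follows from (\ref{b1}).

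Let $\delta\le1$ and $y\le0$. Then $\int_{y-1}^y|u|\le\delta(1+|y|)$, and (\ref{loc}) gives $|\psi(y)|^2\le C(1+|y|)$. The function $h=w\psi=\psi'-\ka\psi$ solves $h'+\ka h=u\psi$. Therefore
\[
h(y)=\int_{-\infty}^ye^{-\ka(y-s)}u\psi\,ds=O\big(\delta(1+|y|)^2\big),\qquad\psi(y)=e^{\ka y}\psi(0)+O\big(\delta(1+|y|)^2\big).
\]
Inserting the second formula in the first, $h(0)=w_1(0)\psi(0)+O(\delta^2)$. By (\ref{Imm}), at the origin,
\[
r=2-\im(h\bar\psi)=2-r\im w_1+O(\delta^2).
\]
Since $r\le C$, both estimates follow.
\end{proof}

\begin{prop}[Limit of the lift]\label{P1}~

As $\e\to0$, $U^\e$ converges locally uniformly on $\R^2\times(\C\setminus\R)$. The limit $U$ extends continuously to $\R^2\times\C$, is even in $\eta$, and satisfies $U(y,0,\cdot)=V_y$. In addition:
\begin{enumerate}
\item[(a)] $|U(x,t,\cdot)-U(x',t',\cdot)|$ is subharmonic on $\C$, for all $(x,t)$ and $(x',t')$.
\item[(b)] $\inf_yV_y\le U(x,t,\cdot)\le\sup_yV_y$ on $\R$. The function $U(x,t,\cdot)$ vanishes on $[B,\infty)$ and is harmonic off $[A,\infty)$.
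\item[(c)] For large $|z|$, $U=\re\big(-4t\ka^3+x\ka+\sum_{n\ge0}a_n\ka^{-2n-1}\big)$, with real $a_n(x,t)$.
\item[(d)] With $P(z)=\re\big[(2B+4z)\sqrt{B-z}\big]$,
\[
\ga_A\le\frac{U(x',t,\cdot)-U(x,t,\cdot)}{x'-x}\le\ga_B,\qquad\Big|\frac{U(x,t',\cdot)-U(x,t,\cdot)}{t'-t}-P\Big|\le C\ga_B .
\]
\end{enumerate}
For each $(x,t)$, $U(x,t,\cdot)$ is the only continuous function satisfying (b), (c), and (a) for $t'=0$.
\end{prop}

\begin{proof}
1. \emph{Compactness.} For bounded $z$, write $a\approx b$ if $|\log(a/b)|\le C(1+|\log\e|+|\log|\eta||)$. By (\ref{Imm}), (\ref{b1}) and Lemma \ref{H1},
\[
|\eta|N^\pm\le|\psi^\pm||\e\psi^\pm_x|,\qquad|\Psi^\pm|^2\le C\e^{-3/4}N^\pm .
\]
The Wronskian $W=\psi^-\psi^+(m^-+m^+)$ does not depend on $(x,t)$, and (\ref{Imm}) gives $|W|^2\ge4\eta^2N^-N^+$. Hence
\be\label{approx}
|\psi^\pm|^2\approx|\Psi^\pm|^2\approx N^\pm,\qquad|W|\approx|\Psi^-||\Psi^+| .
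\ee
In particular $U^\e-\e\log|\psi^-|\to0$ locally uniformly, and $\log|\psi^-|$ is harmonic in $z$.

By (\ref{Ut})--(\ref{b1}), on unit intervals and uniformly in time, $U^\e_x$ is bounded in $L^4$ and $U^\e_t$ in $L^1$ by $C(1+|z|)^{3/2}$. Averaging over short intervals, we see that $U^\e$ is H\"older continuous in $(x,t)$, uniformly in $\e$ and for bounded $z$. Thus a subsequence converges locally uniformly. The limit $U$ is harmonic off $\R$, even in $\eta$, nondecreasing in $x$, and $O((1+|z|)^{3/2})$.

At $t=0$, $q^\e_{y,0}$ tends to the constant $u_0(y)$. So $r\to2\ga_{u_0(y)}$ boundedly, and $U(y,0,\cdot)=V_y$.

\medskip\noindent
2. \emph{Subharmonicity.} Let $\mathsf T(z)\in SL(2,\C)$ be the transfer matrix of (\ref{Lax}) from $(x,t)$ to $(x',t')$. It is entire, so $\log\|\mathsf T\|$ is subharmonic on $\C$. It is diagonal in the bases $\Psi^\pm/|\Psi^\pm|$ taken at these two points. By (\ref{approx}), the determinants of these bases have modulus $\approx1$, and
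\[
\|\mathsf T(z)\|\approx\exp\big(|U^\e(x,t,z)-U^\e(x',t',z)|/\e\big).
\]
Since $\log|\eta|$ is locally integrable, $\e\log\|\mathsf T\|\to|U(x,t,\cdot)-U(x',t',\cdot)|$ in $L^1_{\rm loc}(\C)$. The limit therefore agrees, off $\R$, with a subharmonic function on $\C$.

\medskip\noindent
3. \emph{Boundary values.} Fix $(x,t)$ and $\la_0\in\R$. We claim that
\be\label{range}
\inf_yV_y(\la_0)\le\liminf_{z\to\la_0}U(x,t,z),\qquad\limsup_{z\to\la_0}U(x,t,z)\le\sup_yV_y(\la_0).
\ee
The two proofs are symmetric. For the first, we may assume that the infimum is finite, that is, $\int_{-\infty}^0\ga_{u_0(y)}(\la_0)dy<\infty$.

Let $\phi_L(y)=L^{-1}\phi(y/L)$, where $\phi$ is a smooth probability density supported in $(-2,-1)$ and $L>1+|x|$. The quantity $\int\phi_Lr=-2\int\phi_L'U^\e$ has time derivative $O(1/L)$. By the second formula in (\ref{Ut}), (\ref{b1}) and H\"older's inequality,
\[
\Big|\partial_t\int\phi_LU^\e\Big|\le C\int\phi_L\Lambda r+C\e\le C\Big(\int\phi_Lr\Big)^{1/3}\Big(\int\phi_L\Lambda^2\Big)^{2/3}+C\e .
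\]
We integrate in time, let $\e\to0$, and use the monotonicity in $x$:
\[
U(x,t,z)\ge\int\phi_L(y)V_y(z)\,dy-C\Big(\frac1L+\int\phi_L(y)\ga_{u_0(y)}(z)\,dy\Big)^{1/3}.
\]
Letting $z\to\la_0$ and then $L\to\infty$ proves the claim.

Given $\delta>0$, (\ref{range}) and the local boundedness of $U$ provide $y$ such that $U\ge V_y-\delta$ near $\la_0$. There, $U-V_y\le|U-V_y|\le U-V_y+2\delta$. The upper limit of a subharmonic function at a point is the limit of its means over small discs. So, by Step 2, $\limsup_{z\to\la_0}U$ is at most the lower limit of the means of $U$ over discs shrinking to $\la_0$. In the same way, $\liminf_{z\to\la_0}U$ is at least their upper limit. Hence $U$ has a limit at $\la_0$.

The extension is jointly continuous by the H\"older bound of Step 1. This proves (a) and the first two assertions in (b). If $\la_0<A$, choose $y,y'$ with $V_y<U<V_{y'}$ at $\la_0$. Near $\la_0$, both $U-V_y$ and $V_{y'}-U$ are subharmonic, while $V_y$ and $V_{y'}$ are harmonic. So $U$ is harmonic there.

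\medskip\noindent
4. \emph{Behavior at infinity.} As a function of large $\ka$, $U$ is harmonic in $\re\ka>0$, vanishes on the imaginary axis, and is $O(|\ka|^3)$. By reflection it is the real part of an odd Laurent series with real coefficients. To obtain (c) it suffices to show that
\be\label{ray}
U=\al x+8\al^3t+O(1/\al)\qquad\hbox{for }\ka=\al(1+i),\quad\al\to+\infty .
\ee
Here $\la=0$. By (\ref{b2}), $U^\e_x=\al+O(Mu/\al)$ and
\[
-3ur+r^3=8\al^3-24\al^2\im\Big(w_1-\frac u{2\ka}\Big)+O\big((Mu)^2/\al\big).
\]
The term $w_1-u/2\ka=-\e\partial_xw_1/2\ka$ tends to zero in distributions, uniformly in time. Testing (\ref{Ut}) against a fixed bump function and using (\ref{HL}), we get (\ref{ray}).

\medskip\noindent
5. \emph{Uniqueness.} Let $U_1,U_2$ be as in the last sentence of the statement, and suppose that $U_1>U_2$ at some $\la_0\in\R$. By (b), there is $y$ with $U_1>V_y>U_2$ at $\la_0$. Then $U_1-U_2=|U_1-V_y|+|U_2-V_y|$ is subharmonic near $\la_0$. Thus $(U_1-U_2)_+$ is subharmonic on $\C$. It tends to zero at infinity, so it vanishes. By symmetry $U_1=U_2$, and the whole family $U^\e$ converges.

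\medskip\noindent
6. \emph{Proof of} (d). The first quotient is nonnegative, subharmonic, harmonic off $[A,\infty)$, zero on $[B,\infty)$, and equal to $\re\ka+o(1)$ at infinity. The maximum principle gives both bounds.

Let $Z$ be the second quotient, and choose $C$ with $|P|\le C\ga_B$ on $[A,B]$. At a point of $[A,B)$ where $Z>P+C\ga_B$, we have $Z>0$, so $Z$ is subharmonic nearby. Hence $(Z-P-C\ga_B)_+$ is subharmonic on $\C$ and tends to zero at infinity. It therefore vanishes. The lower bound is proved in the same way.
\end{proof}

\section{The local spectrum}\label{S3}

From now on $t>0$, and
\[
f_y:=U(x,t,\cdot)-V_y .
\]
Since $f_y$ is continuous and $|f_y|$ is subharmonic, both $(f_y)_+$ and $(f_y)_-$ are subharmonic. So $\Delta f_y$ is a signed measure on $\R$ without atoms. Its variation on bounded sets is locally bounded in $(x,t,y)$.

\begin{lem}[The nodal line]\label{nodal}~

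There is a unique $\la_*=\la_*(x,t,y)\in\R$ such that, off the real axis, $f_y<0$ near each $\la<\la_*$ and $f_y>0$ near each $\la>\la_*$. Thus $f_y(\la_*)=0$ and, on $\R$,
\be\label{signs}
(\la-\la_*)f_y\ge0,\qquad(\la-\la_*)\Delta f_y\ge0 .
\ee
Moreover, with $C$ locally uniform in $(x,t,y)$,
\be\label{cone}
|f_y(z)|\le C\eta\quad\hbox{if }|\la-\la_*|\le\eta\le\tfrac12,\qquad f_y(\la_*+i\eta)=o(\eta)\quad\hbox{as }\eta\downarrow0 .
\ee
The function $\la_*$ is continuous, strictly decreasing in $x$, and an increasing bijection of $\R$ in $y$.
\end{lem}

\begin{proof}
1. Write $f=f_y$, and let $\mathcal Z$ be its zero set in the upper half-plane $\C_+$. It is a locally finite graph of analytic arcs, with no endpoints and no cycles. Let $\vartheta=\arg\ka\in(-\frac\pi2,0)$. By (c), and the analogous expansion of $V_y$,
\[
\frac f{|\ka|^2\re\ka}\longrightarrow-4t(4\cos^2\vartheta-3)\qquad\hbox{in }C^1_\vartheta,\hbox{ as }|\ka|\to\infty .
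\]
So, outside a large disc, $\mathcal Z$ is a single arc. We have $f<0$ on the side of the negative axis, and $f>0$ on the other side.

Consider a bounded simple path in $\mathcal Z$ which leaves every compact subset of $\C_+$. Its cluster set is a real interval on which $f=0$. If this interval had interior points, $f$ would extend across them by odd reflection. Then $f/\eta$ would be continuous and vanish on a real interval, forcing $f\equiv0$. Hence the path converges to a real point.

Continuing the arc that comes from infinity, we obtain a simple curve $\mathcal C\subset\mathcal Z$ ending at some $\la_*\in\R$. Suppose $\mathcal Z\ne\mathcal C$. Continue another arc of $\mathcal Z$ in both directions, and follow $\mathcal C$ towards $\la_*$ if $\mathcal C$ is met. This produces a bounded simple arc in $\mathcal Z$ with both ends on $\R$. Together with its mirror image, it encloses a bounded open set on whose boundary $|f|=0$. As $|f|$ is subharmonic, $f$ vanishes on that set, which is impossible.

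So $\mathcal Z=\mathcal C$, and the first assertion follows. It implies (\ref{signs}), because $f=\pm|f|$ near each real $\la\ne\la_*$.

\medskip\noindent
2. Translate $z$ so that $\la_*=0$, and let $\mu=\Delta f/2\pi$. For $|z|<1$,
\[
f(z)=\int_{-2}^2\log|z-s|\,d\mu(s)+h(z),
\]
where $h$ is harmonic, even in $\eta$, and bounded in $C^2$. By (\ref{signs}),
\[
\partial_\la f(i\eta)=-\int_{-2}^2\frac{|s|}{s^2+\eta^2}\,d|\mu|(s)+O(1).
\]
On the other hand, in $\C_+$ the function $f$ is the Poisson integral of $f\mathbf 1_{[-2,2]}$, plus a harmonic function vanishing on $(-2,2)$. Since $sf(s)\ge0$,
\[
\partial_\la f(i\eta)=\frac2\pi\int_{-2}^2\frac{\eta\,sf(s)}{(s^2+\eta^2)^2}\,ds+O(1)\ge-C .
\]
Comparing the two formulas gives $\int_{-2}^2|s|^{-1}d|\mu|\le C$. Hence $\nabla f$ is bounded in the cone $|\la|\le\eta\le\frac12$. By dominated convergence, $\partial_\eta f(i\eta)\to0$. This proves (\ref{cone}).

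\medskip\noindent
3. Since $f$ increases with $x$ and decreases with $y$, $\la_*$ is monotone in both variables. By (d) and (\ref{gam}), an increment of $x$ or of $y$ changes $f(\la+i\eta)$ by at least $c\eta$, for some $c>0$ and all small $\eta$. So (\ref{cone}) makes the monotonicity strict.

Suppose that the parameters converge to $(x,t,y)$, while the corresponding points $\la_*$ tend to $\la'\in[-\infty,\infty]$, with $\la'\ne\la_*(x,t,y)$. Passing to the limit in (\ref{signs}), we get $f=0$ and $\Delta f=0$ between $\la'$ and $\la_*(x,t,y)$. As $f$ is even in $\eta$, this forces $f\equiv0$. Thus $\la_*$ is continuous.

Finally, if $\la<A$, then $f_y(\la)\to+\infty$ as $y\to-\infty$. If $\la>B$, then $U(\la+i\eta)=O(\eta)$, while $V_y(\la+i\eta)\ge cy\eta$ for $y>0$ and small $\eta$. Hence $\la_*\to\pm\infty$ as $y\to\pm\infty$.
\end{proof}

Let $Y(x,t,\cdot)$ be the inverse of $\la_*(x,t,\cdot)$. It is jointly continuous, and strictly increasing in $x$ and $\la$. Define
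\[
e(x,t,\la):=u_0(Y(x,t,\la)),\qquad\Sigma(x,t):=\{\la:\la\ge e(x,t,\la)\}.
\]
Fix $(x_0,t_0,\la_0)$, and let $y_0=Y(x_0,t_0,\la_0)$. The following statements hold for all $(x,t)$ near $(x_0,t_0)$, in a fixed neighborhood of $\la_0$:
\be\label{bg}
\begin{aligned}
&\hbox{if }\la_0>u_0(y_0),\quad\hbox{then }f_{y_0}=0\hbox{ on the real axis};\\
&\hbox{if }\la_0<u_0(y_0),\quad\hbox{then }f_{y_0}\hbox{ is harmonic}.
\end{aligned}
\ee
Indeed, in the first case $U(\la)=V_{Y(\la)}(\la)=V_{y_0}(\la)$. In the second case, take $y_1<y_0<y_2$ close to $y_0$. Then $\Delta f_{y_1}=\Delta f_{y_0}=\Delta f_{y_2}$ near $\la_0$, while $\Delta f_{y_2}\le0\le\Delta f_{y_1}$ by (\ref{signs}).

It remains to study the \emph{crossings}, that is, the solutions of $\la=e(x,t,\la)$. A crossing $\la_0$ at $(x_0,t_0)$ is called \emph{stable} if it lies in an open interval on which, for all $(x,t)$ near $(x_0,t_0)$, the function $\la-e(x,t,\la)$ has exactly one zero and changes sign. This zero is then continuous in $(x,t)$.

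\subsection{Crossings where $u_0'\ne0$}

Let $\la_0=u_0(y_0)$ be a crossing at $(x_0,t_0)$, with $u_0'(y_0)\ne0$. Choose $y_1<y_0<y_2$ such that $u_0'\ne0$ on $[y_1,y_2]$, and let $a=|(u_0^{-1})'|$ on the image of this interval. We take $(x,t)$ near $(x_0,t_0)$ and $\la$ in a small interval $J$ around $\la_0$, so that $y_1<Y<y_2$. Put
\[
v=\begin{cases}f_{y_2}&\hbox{if }u_0'(y_0)>0,\\-f_{y_1}&\hbox{if }u_0'(y_0)<0,\end{cases}\qquad\varphi(\la)=\int_{y_1}^{y_2}(u_0-\la)_+^{1/2}dy .
\]
The substitution $s=u_0(y)$ shows that $\varphi$ is smooth on $J$. We have, on $J$,
\be\label{obst}
\begin{aligned}
b(\la)&:=v(\la)+\varphi(\la)=\int_{\la<s<e(\la)}(s-\la)^{1/2}a(s)\,ds,\\
-\Delta v&=2\pi\rho\,d\la,\qquad\rho(\la):=\frac1{2\pi}\int_{e(\la)<s<\la}(\la-s)^{-1/2}a(s)\,ds .
\end{aligned}
\ee
The first line expresses $U(\la)=V_{Y(\la)}(\la)$. For the second, (\ref{signs}) gives $\Delta V_{y'}\le\Delta U\le\Delta V_{y''}$ on any interval where $y'<Y<y''$. It then suffices to shrink the interval, since $Y$ is continuous. Note that $\rho$ is continuous in $(x,t,\la)$, and that $b\rho=0$.

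\begin{lem}\label{LS}
After shrinking $J$, there are functions $S(x,t,\cdot)\in C^\infty(J)$, bounded in each $C^n(J)$ uniformly in $(x,t)$, such that $\min\{S,0\}=-\pi^2\rho^2$ and
\be\label{Ssign}
S<0\iff\la>e,\qquad S>0\ \Longrightarrow\ \la<e .
\ee
\end{lem}

\begin{proof}
Let $\sigma=\rho\mathbf 1_J$ and $H\sigma(\la)={\rm p.v.}\int\sigma(s)(\la-s)^{-1}ds$. In the disc with diameter $J$, $v=-\int\log|z-s|\sigma(s)ds+h$, with $h$ harmonic and uniformly bounded. Thus $b'=p-H\sigma$ on $J$, where $p=\varphi'+h'$ is smooth. Since $b\sigma=0$, we have $b'\sigma=0$ a.e., that is, $\sigma H\sigma=p\sigma$.

Let $\chi\in C_c^\infty(J)$ be equal to $1$ near $\la_0$. By the classical identity $(H\sigma)^2-\pi^2\sigma^2=2H(\sigma H\sigma)$, almost everywhere near $\la_0$,
\[
(b')^2-\pi^2\rho^2=p^2-2\int\frac{(\chi p)(\la)-(\chi p)(s)}{\la-s}\,\sigma(s)\,ds+2H\big((1-\chi)\sigma H\sigma\big).
\]
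Call $S$ the right-hand side. It is smooth near $\la_0$, with uniform bounds, because $(1-\chi)\sigma H\sigma$ is bounded in $L^1$ and vanishes near $\la_0$.

From $b'\rho=0$ we get $\min\{S,0\}=-\pi^2\rho^2$, which gives the equivalence in (\ref{Ssign}). Near a point where $S>0$ we have $\rho=0$, so $b$ is smooth and $b'\ne0$. As $b\ge0$, it follows that $b>0$ at that point, and hence $\la<e$.
\end{proof}

By (\ref{Ssign}), $S$ vanishes at each crossing. We say that the crossing is of \emph{type I} if this zero is simple. Equivalently, $\rho$ is comparable to $|\la-\la_0|^{1/2}$ on one side of $\la_0$.

\begin{lem}\label{LI}
Crossings of type I are stable. For each $t>0$, the set of those $x$ which have a crossing with $u_0'(Y)\ne0$ that is not of type I has Hausdorff dimension at most $2/3$.
\end{lem}

\begin{proof}
1. Let $\la_0$ be of type I. On the side of $\la_0$ where $S(x_0,t_0,\cdot)<0$, the continuity of $\rho$ gives $S(x,t,\cdot)\to S(x_0,t_0,\cdot)$ as $(x,t)\to(x_0,t_0)$. By the uniform $C^2$ bound, $S$ and $S'$ also converge at $\la_0$. The same bound then shows that $S(x,t,\cdot)$ has exactly one zero in a fixed interval around $\la_0$, and that this zero is simple. Stability follows from (\ref{Ssign}).

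2. Fix $t$. By a countable covering, we may restrict $(x,\la)$ to one of the neighborhoods above. There $e$ is strictly monotone in $x$, so each $\la$ is a crossing for at most one value $x=\xi(\la)$.

Suppose that $S'=0$ and $S''\ne0$ at a crossing $(x,\la)$. By (\ref{Ssign}), $\la'-e(x,t,\la')$ has the same strict sign for all nearby $\la'\ne\la$. Then $\la$ is a strict local extremum of $\xi$ on its domain. There are only countably many such points.

Now let $(x,\la)$ and $(x',\la')$ be two crossings at which $S'=S''=0$. Label them so that $e(x,t,\cdot)\le e(x',t,\cdot)$. In particular $e(x,t,\la')\le\la'$. Apply (\ref{cone}) at $z=\la'+i\eta$, for both $x$ and $x'$. Together with (d) and (\ref{gam}), this gives
\[
c\eta|x'-x|\le|U(x',t,z)-U(x,t,z)|=\int_{e(x,t,\la')}^{\la'}\ga_s(z)a(s)\,ds+o(\eta)\le\pi\eta\,\rho(x,t,\la')+o(\eta).
\]
By Taylor's formula, $|S(x,t,\la')|\le C|\la'-\la|^3$. Hence $|x'-x|\le C|\la'-\la|^{3/2}$, and the dimension bound follows.
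\end{proof}

\subsection{Crossings at degenerate critical points}

A crossing $\la_0=u_0(y_0)$ is of \emph{type II} if $u_0'(y_0)=u_0''(y_0)=0$. Such crossings cannot be discarded, since $u_0$ may be constant on an interval.

\begin{lem}\label{LII}
Crossings of type II are stable, and $\la-e$ changes from negative to positive there.
\end{lem}

\begin{proof}
In the variable $y=Y(\la)$, the function $\la-e$ becomes $d(y)=\la_*(y)-u_0(y)$.

\medskip\noindent
1. We claim that, at $(x_0,t_0)$, $(y-y_0)d(y)>0$ for $0<|y-y_0|\le\delta$, if $\delta$ is small. Suppose that this fails at $y$, and let $\eta$ be the maximum of $|u_0-\la_0|$ between $y_0$ and $y$. Then $0<|\la_*(y)-\la_0|\le\eta$. So (\ref{cone}) applies at $z=\la_0+i\eta$ to both $f_y$ and $f_{y_0}$, and
\[
c\,\eta^{1/2}|y-y_0|\le|V_y(z)-V_{y_0}(z)|=|f_y(z)-f_{y_0}(z)|\le C\eta .
\]
Since $\eta=o(|y-y_0|^2)$, this is impossible for $y$ close to $y_0$.

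\medskip\noindent
2. Let $(x,t)$ be close to $(x_0,t_0)$. Then $\pm d(y_0\pm\delta)>0$, and all the zeros of $d$ in $[y_0-\delta,y_0+\delta]$ are close to $y_0$. Let $y$ be the largest one, and $c=u_0(y)$.

If $c\le\la\le\la_*(y_0+\delta)$, then $u_0\le\la_*\le\la$ on $[y,Y(\la)]$, and so $f_y(\la)=0$. Consider
\[
F(\zeta)=f_y(c-\zeta^2)
\]
in a half-disc $\re\zeta>0$, $|\zeta|<2R_0$, with $R_0$ small and independent of $(x,t)$. It vanishes on the imaginary axis and, by Lemma \ref{nodal}, is nonnegative near each point $i\tau\ne0$. By (\ref{signs}), $-\Delta F=2\pi\nu$, where $\nu\ge0$ is carried by the positive real axis and has bounded mass.

Subtract from $F$ the Green potential of $\nu$, and reflect across the imaginary axis. The remainder is harmonic off the origin, odd, and bounded in $L^2$, so the origin is removable. Thus, for $|\zeta|\le R_0$ and some $a_0\in\R$,
\be\label{Fexp}
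F(\zeta)=\int\log\Big|\frac{\zeta+s}{\zeta-s}\Big|\,d\nu(s)+a_0\re\zeta+O(|\zeta|^2\re\zeta),
\ee
uniformly in $(x,t)$. The sign of the normal derivative at $i\tau$ gives
\[
a_0+\int\frac{2s}{s^2+\tau^2}\,d\nu(s)\ge-C\tau^2 .
\]
Since $\log|\frac{\tau+s}{\tau-s}|\ge\frac{2\tau s}{s^2+\tau^2}$ for $\tau,s>0$, we conclude that $F(\tau)\ge-C\tau^3$ for $0<\tau\le R_0$.

\medskip\noindent
3. Suppose that $d$ has another zero $y'\in[y_0-\delta,y)$. Then $c':=u_0(y')=\la_*(y')<c$ and $f_{y'}(c')=0$. By Step 2,
\[
\int_{y'}^y(u_0-c')_+^{1/2}=-f_y(c')\le C(c-c')^{3/2}=\frac{3C}2\int_{y'}^y(u_0-c')_+^{1/2}u_0' .
\]
The first integral is positive, and $u_0'$ is as small as we wish on $[y',y]$. This is a contradiction.
\end{proof}

\section{Proof of the Main Theorems}\label{S4}

\subsection{Proof of Theorem \ref{T1}}~

\medskip\noindent
1. {\bf Finitely many phases.} Call $(x_0,t_0)$ \emph{regular} if all its crossings are of type I or II. The nondegenerate critical points of $u_0$ form a countable set. For fixed $t$, each of them produces a crossing for at most one $x$, as $\la_*$ is strictly monotone in $x$. So, by Lemma \ref{LI}, the non-regular points of each time slice have dimension at most $2/3$.

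Let $(x_0,t_0)$ be regular. Its crossings are stable, hence isolated, and they form a compact subset of $[A,B]$. So they are finitely many. Their number is odd, because $\la-e$ changes sign at each of them, and has the sign of $\la$ for large $|\la|$. By compactness, no other crossings appear for nearby $(x,t)$. Therefore $\Sigma(x,t)$ has the form (\ref{Sigma}) near $(x_0,t_0)$, with constant $g$ and continuous $E_j$, and the $E_j$ are the solutions of (\ref{Hopf}).

We define $\Omega$ as the union of such neighborhoods, taken small enough for Steps 2 and 3. Part (1) of the theorem follows.

\medskip\noindent
2. {\bf The derivatives of $U$.} For $n=1,3$, let
\[
\Gamma_n(z;\Sigma)=\re\int_{E_0}^z\frac{p_n}{\sqrt R}.
\]
These functions are harmonic off $\Sigma$ and vanish on $\Sigma$. At infinity they equal $\re\ka+o(1)$ and $\re(-4\ka^3)+o(1)$, respectively. We claim that, in $\Omega$ and for $z\ne E_j$,
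\be\label{dU}
U_x=\Gamma_1(z;\Sigma(x,t)),\qquad U_t=\Gamma_3(z;\Sigma(x,t)).
\ee
By (d), the difference quotients of $U$ are locally bounded in $z$. By (\ref{bg}), for small increments they are harmonic near any given compact subset of $\C\setminus\Sigma$, and vanish on any given compact subset of the interior of $\Sigma$ in $\R$. By (c) and the bound on a large circle, they have the above behavior at infinity, with a uniform error $O(|\ka|^{-1})$.

Hence any limit of these quotients differs from $\Gamma_n$ by a bounded harmonic function on $\C\setminus\Sigma$, which tends to zero at infinity and at all points of $\Sigma$ except possibly the $E_j$. Such a function vanishes. This proves (\ref{dU}).

\medskip\noindent
3. {\bf Smoothness.} Assume that all the $E_j$ are of class $C^n$, with $n\ge0$. By (\ref{dU}), $U$ is of class $C^{n+1}$ in $(x,t)$, uniformly for $z$ in compact sets avoiding the $E_j$. We show that each crossing $c=E_j(x,t)$ is then of class $C^{n+1}$. Let $\la_0=E_j(x_0,t_0)$, and let $\chi\in C_c^\infty(\C)$ be equal to $1$ near $\la_0$, with small support.

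\emph{Type I.} Let $\varsigma=1$ if the adjacent band lies to the right of $c$, and $\varsigma=-1$ otherwise. With $\tilde\ga_s(z)=\re\sqrt{\varsigma(s-z)}$, define for $s$ near $\la_0$
\[
\mathcal B(x,t,s)=\iint_\C v\,[\Delta,\chi]\tilde\ga_s-\int_0^\infty(\chi\varphi)(s+\varsigma\tau)\,\tau^{-1/2}d\tau .
\]
The commutator is supported away from the $E_j$. So $\mathcal B$ and all its $s$-derivatives are of class $C^{n+1}$.

If $s$ lies in the band, then $v=-\varphi$ on the support of $\chi\Delta\tilde\ga_s$. By Green's formula and (\ref{obst}),
\[
\mathcal B=\langle\Delta v,\chi\tilde\ga_s\rangle=-2\pi\Big|\int_c^s\rho(\la)|s-\la|^{1/2}d\la\Big| .
\]
This is comparable to $-(s-c)^2$, because $\rho$ is comparable to $|\la-c|^{1/2}$. Therefore $\mathcal B_s(x,t,c)=0$ and $\mathcal B_{ss}(x,t,c)\ne0$. The implicit function theorem gives $c\in C^{n+1}$.

\emph{Type II.} Let $y(x,t)=Y(x,t,c)$, and now define
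\[
\mathcal B(x,t,y,s)=\iint_\C f_y\,[\Delta,\chi]\ga_s,\qquad\mathcal A(x,t,y)=\mathcal B_s(x,t,y,u_0(y)).
\]
The function $\mathcal A$ is of class $C^{n+1}$ near $(x_0,t_0,y_0)$. Take $y=y(x,t)$. For $\la<c$ near $c$, Lemma \ref{LII} gives $u_0>\la$ on $[Y(\la),y]$. By (\ref{bg}), $f_y$ is harmonic near such $\la$. So $\nu=0$ in (\ref{Fexp}), and $a_0=0$ by (\ref{cone}).

Consequently $\Delta f_y$ has density $O((\la-c)_+^{1/2})$, and $\mathcal B=\langle\Delta f_y,\chi\ga_s\rangle=O((s-c)^2)$ for $s\ge c$. Thus $\mathcal A(x,t,y(x,t))=0$. Next, for $s\ge\la_0$, Green's formula gives
\[
\mathcal B_y(x_0,t_0,y_0,s)=-\iint_\C\ga_{\la_0}[\Delta,\chi]\ga_s=-\int_{\la_0}^s\Big(\frac{s-\la}{\la-\la_0}\Big)^{1/2}d\la=-\frac\pi2(s-\la_0).
\]
As $u_0'(y_0)=0$, we obtain $\mathcal A_y(x_0,t_0,y_0)=-\pi/2$. So $y(x,t)$ and $c=u_0(y(x,t))$ are of class $C^{n+1}$.

The conditions $\mathcal B_{ss}\ne0$ and $\mathcal A_y\ne0$ hold in a neighborhood that does not depend on $n$. By induction, the $E_j$ are $C^\infty$ there.

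\medskip\noindent
4. {\bf The Whitham equations.} From (\ref{dU}) we get $\partial_t\Gamma_1=\partial_x\Gamma_3$. Differentiating in $z$,
\[
\partial_t\Big(\frac{p_1}{\sqrt R}\Big)=\partial_x\Big(\frac{p_3}{\sqrt R}\Big).
\]
As in \cite{FFM}, the coefficients of $(z-E_j)^{-3/2}$ give $p_1(E_j)\partial_tE_j=p_3(E_j)\partial_xE_j$. The polynomial $p_1$ has degree $g$ and a zero inside each bounded gap, so $p_1(E_j)\ne0$. This proves part (2).

\medskip\noindent
5. {\bf Local limits are reflectionless.} We shall use the following classical description of the isospectral torus.

\begin{prop}[see \cite{Cr,SY,GH}]\label{torus}
Let $\Sigma\subset[A,\infty)$ be of the form (\ref{Sigma}). Let $\mathcal T(\Sigma)$ be the set of $q\in\mathcal Q$ such that $-\partial^2+q$ has spectrum $\Sigma$ and
\be\label{refl}
m^-(\la+i0;q)=-\overline{m^+(\la+i0;q)}\qquad\hbox{for a.e. }\la\in\Sigma .
\ee
Then $\theta\mapsto Q_\Sigma(\theta+k\,\cdot)$ is a smooth embedding of $\T^g$ with image $\mathcal T(\Sigma)$. In this parametrization, the KdV vector field is the constant field $\omega$.
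\end{prop}

No a priori bound on $q$ is needed here. The two conditions force $m^\pm$ to be the Weyl functions of a finite-gap potential, and the Borg-Marchenko uniqueness theorem then identifies $q$.

Fix $t>0$ and a compact interval $I_0$ with $I_0\times\{t\}\subset\Omega$. Let $\mathbb P^\e$ be the image of Lebesgue measure on $I_0$ under $x\mapsto(x,q^\e_{x,t})\in I_0\times\mathcal Q$. By Lemma \ref{H1},
\be\label{tight}
\int_{I_0}\|q^\e_{x,t}\|^2_{H^1(-L,L)}\,dx\le C_L\qquad\hbox{for all }L .
\ee
So the family $\mathbb P^\e$ is tight. Let $\mathbb P$ be a limit point. Its first marginal is Lebesgue measure. It is invariant under translations of $q$, since translating $q^\e_{x,t}$ by $X$ amounts to translating $x$ by $\e X$.

Let $\eta>0$. The diagonal Green function at the origin is $G=1/(m^-+m^+)$. Following \cite{Ko}, we consider
\be\label{K}
K:=\frac{r^-+r^+}\eta-4\im G=\Big(\frac1{|\im m^-|}+\frac1{|\im m^+|}\Big)\frac{|m^-+\overline{m^+}|^2}{|m^-+m^+|^2},
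\ee
where the equality comes from (\ref{Imm}). Both $K$ and $\im G$ are nonnegative continuous functions of $q\in\mathcal Q$.

For an interval $I\subset I_0$, put $\Gamma_I(z)=\int_I\Gamma_1(z;\Sigma(x,t))\,dx$. Since $r^\pm=\mp\e\partial_x\log N^\pm$ and $\re m^-=\e\partial_x\log|\psi^-|$, Proposition \ref{P1}, (\ref{approx}) and (\ref{dU}) give
\[
\int_Ir^\pm dx\to2\Gamma_I,\qquad\re\int_Im^-dx\to\Gamma_I,
\]
locally uniformly in $\C_+$. The Riccati equations $\mp\e m^\pm_x=u-z-(m^\pm)^2$ imply the identity
\[
G+\partial_zm^-=-\e\partial_x(G\,\partial_zm^-),
\]
which goes back to \cite{JM}. By the Schwarz-Pick lemma, $|\partial_zm^-|\le|\im m^-|/\eta$, so $|G\,\partial_zm^-|\le1/\eta$. Hence $\int_I\im G\,dx\to\partial_\eta\Gamma_I$. Passing to the limit,
\be\label{KP}
\int_{I\times\mathcal Q}K\,d\mathbb P\le4\Big(\frac{\Gamma_I}\eta-\partial_\eta\Gamma_I\Big),\qquad\int_{I\times\mathcal Q}\im G\,d\mathbb P\le\partial_\eta\Gamma_I .
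\ee

Let $J$ be a compact interval lying in the interior of $\Sigma(x,t)$ for all $x\in\bar I$. Then $\Gamma_I$ extends harmonically across $J$ by odd reflection. So the first bound in (\ref{KP}) is $O(\eta^2)$, uniformly for $\la\in J$. The functions $m^\pm$ have finite boundary values almost everywhere. By (\ref{K}) and Fatou's lemma, the identity (\ref{refl}) holds a.e.\ on $J$, for $\mathbb P$-a.e.\ $(x,q)\in I\times\mathcal Q$.

If instead $J$ is disjoint from $\Sigma(x,t)$ for all $x\in\bar I$, the second bound in (\ref{KP}) is $O(\eta)$ on $J$. By Stieltjes inversion, the measure representing $G$ gives no mass to the interior of $J$, almost surely. By translation invariance, the same holds for the diagonal Green function at every rational point. So $-\partial^2+q$ has no spectrum in the interior of $J$.

Using countably many pairs $(I,J)$, we find that for $\mathbb P$-a.e.\ $(x,q)$ the spectrum is contained in $\Sigma(x,t)$, and (\ref{refl}) holds on $\Sigma(x,t)$. The inclusion is an equality: on an interval of the resolvent set, (\ref{refl}) would give $m^-+m^+\equiv0$. Thus
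\be\label{supp}
q\in\mathcal T(\Sigma(x,t))\qquad\hbox{for $\mathbb P$-a.e. }(x,q).
\ee
The distance in $C([-L,L])$ from $q$ to $\mathcal T(\Sigma(x,t))$ is continuous in $(x,q)$, and (\ref{supp}) holds for every limit point $\mathbb P$. This proves (\ref{osc1}) on $I_0$. By part (1), it holds locally in measure on $\R$.

\medskip\noindent
6. {\bf The fast time.} Since $U^\e$ converges locally uniformly, Step 5 applies to $q^\e_{x,t+\e T}$ for each fixed $T$, with the same torus $\mathcal T(\Sigma(x,t))$.

Suppose that the left-hand side of (\ref{osc2}) exceeds some $\delta>0$ on subsets of $I_0$ of measure at least $\delta$, along a sequence $\e_n\to0$. By (\ref{tight}), Chebyshev's inequality and a diagonal argument, we can pass to a subsequence and choose points $x_n\to x$ in these subsets such that
\[
q_n(X,T)=u^{\e_n}(x_n+\e_nX,t+\e_nT)
\]
has two properties. It is bounded in $L^2_{\rm loc}(\R_T;H^1_{\rm loc})$, and the distance in $C(\R)$ from $q_n(\cdot,T)$ to $\mathcal T(\Sigma(x,t))$ tends to zero, locally in measure in $T$.

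The $q_n$ solve KdV with $\e=1$, so $\partial_Tq_n$ is bounded in $L^1_{\rm loc}(\R_T;H^{-2}_{\rm loc})$. By the Aubin-Lions-Simon lemma \cite{Si}, a subsequence converges in $L^2_{\rm loc}(\R^2)$. The limit is a weak solution of KdV with values in $\mathcal T(\Sigma(x,t))$. Testing against finitely many functions which embed this torus in a Euclidean space, we see that the limit is an integral curve of the field $\omega$. So it has the form (\ref{FG}), contrary to the choice of $x_n$. This proves (\ref{osc2}), and Theorem \ref{T1} follows. \qed

\subsection{Proof of Corollary \ref{C1}}~

\medskip

Disintegrate a limit point from Step 5 as $\mathbb P=dx\otimes\mathbb P_x$. By (\ref{supp}), for a.e.\ $x$ the probability $\mathbb P_x$ is a measure on $\T^g$, invariant under $\theta\mapsto\theta+kX$. If the components of $k$ are rationally independent, it is the Haar measure. All the $\mathbb P^\e$ have the same first marginal, so one may test against bounded measurable functions of $x$. This gives the first assertion.

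By (\ref{FG}), the integral of $Q_\Sigma$ against any invariant probability equals $\bar Q_\Sigma$. The function $q\mapsto q(0)$ is uniformly integrable for the measures $\mathbb P^\e$, by the conservation of mass. The second assertion follows. \qed

\section{Final remarks}

\noindent{\bf 1. Relation with the Lax-Levermore problem.} Fix $\la$ and let $y$ increase. Where $u_0(y)>\la$, the value $V_y(\la)$ grows and the density of $\Delta V_y$ at $\la$ stays constant. Where $u_0(y)<\la$, the opposite happens. The pair therefore climbs a staircase, and (\ref{bg}) says that $U$ and $\Delta U$ stay on the same staircase at all times. For a single well it has one vertical step, whose ends correspond to the two constraints in \cite{LL}. Further wells only add steps, and the proof never locates an individual eigenvalue. This is why tunnelling causes no difficulty.

\medskip

\noindent{\bf 2. What remains open.} We do not know whether the exponent $2/3$ can be lowered. Nor do we know whether $k(x,t)$ can be resonant on a set of positive measure. On such a set Theorem \ref{T1} still holds, but the averages in Corollary \ref{C1} could depend on the phases. These are lower order corrections to $U^\e$, which our limit does not retain.

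\appendix

\section{Proof of (\ref{En}) and (\ref{Ut})}\label{A}

By scaling, take $\e=1$. For (\ref{En}), let $p=u+\ka^2=v'+v^2$. Then $u^3+3\ka^2u^2=p^3-3\ka^4p+2\ka^6$. Modulo exact derivatives,
\[
\tfrac12(p')^2=\tfrac12(v'')^2-(v')^3+2v^2(v')^2,\qquad p^3=(v')^3+3v^2(v')^2+v^6,\qquad p=v^2 .
\]
The boundary terms cancel, since $v$ is periodic or tends to $\ka$ at both ends. It remains to note that $v^6-3\ka^4v^2+2\ka^6=(v^2-\ka^2)^2(v^2+2\ka^2)$.

For (\ref{Ut}), write the second equation in (\ref{Lax}) as $\psi_t=-4\psi'''+6u\psi'+3u'\psi$. Then
\[
\partial_t|\psi|^2=\partial_x\big(-8\re\bar\psi\psi''+4|\psi'|^2+6u|\psi|^2\big)=\partial_x\big(4|\psi'|^2+(8\la-2u)|\psi|^2\big).
\]
Integration over $(-\infty,x)$ gives the first equality. Next, $r'=2j-r^2$ and $j'=|\psi'|^2/N+(u-\la)r-jr$. Hence
\[
\frac{|\psi'|^2}N=(\la-u)r+\frac{r^3}2+\Big(j+\frac{r^2}4\Big)',
\]
which gives the second.

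\begin{thebibliography}{99}

\bibitem{AN} A. Aggarwal and M. Nicoletti, \emph{Hydrodynamic limit of the Toda lattice}, arXiv:2611.23805.

\bibitem{AMV} M. A. Alejo, C. Mu\~noz and L. Vega, \emph{The Gardner equation and the $L^2$-stability of the $N$-soliton solution of the Korteweg-de Vries equation}, Trans. Amer. Math. Soc. 365 (2013).

\bibitem{BS} J. L. Bona and R. Smith, \emph{The initial-value problem for the Korteweg-de Vries equation}, Philos. Trans. Roy. Soc. London A 278 (1975).

\bibitem{CG1} T. Claeys and T. Grava, \emph{Universality of the break-up profile for the KdV equation in the small dispersion limit using the Riemann-Hilbert approach}, Comm. Math. Phys. 286 (2009).

\bibitem{CG2} T. Claeys and T. Grava, \emph{Solitonic asymptotics for the Korteweg-de Vries equation in the small dispersion limit}, SIAM J. Math. Anal. 42 (2010).

\bibitem{CL} E. A. Coddington and N. Levinson, \emph{Theory of Ordinary Differential Equations}, McGraw-Hill, 1955.

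\bibitem{Cr} W. Craig, \emph{The trace formula for Schr\"odinger operators on the line}, Comm. Math. Phys. 126 (1989).

\bibitem{CS} W. Craig and B. Simon, \emph{Subharmonicity of the Lyaponov index}, Duke Math. J. 50 (1983).

\bibitem{DKM} P. Deift, T. Kriecherbauer and K. T.-R. McLaughlin, \emph{New results on the equilibrium measure for logarithmic potentials in the presence of an external field}, J. Approx. Theory 95 (1998).

\bibitem{DVZ} P. Deift, S. Venakides and X. Zhou, \emph{New results in small dispersion KdV by an extension of the steepest descent method for Riemann-Hilbert problems}, Int. Math. Res. Not. (1997); see also Proc. Natl. Acad. Sci. USA 95 (1998).

\bibitem{EKV} G. A. El, A. L. Krylov and S. Venakides, \emph{Unified approach to KdV modulations}, Comm. Pure Appl. Math. 54 (2001).

\bibitem{FR} X. Fern\'andez-Real and X. Ros-Oton, \emph{Free boundary regularity for almost every solution to the Signorini problem}, Arch. Ration. Mech. Anal. 240 (2021).

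\bibitem{FFM} H. Flaschka, M. G. Forest and D. W. McLaughlin, \emph{Multiphase averaging and the inverse spectral solution of the Korteweg-de Vries equation}, Comm. Pure Appl. Math. 33 (1980).

\bibitem{Ge} P. G\'erard, \emph{The zero dispersion limit for the Benjamin-Ono equation on the line}, arXiv:2307.12768.

\bibitem{GH} F. Gesztesy and H. Holden, \emph{Soliton Equations and Their Algebro-Geometric Solutions}, Vol. I, Cambridge University Press, 2003.

\bibitem{Gr} T. Grava, \emph{Riemann-Hilbert problem for the small dispersion limit of the KdV equation and linear overdetermined systems of Euler-Poisson-Darboux type}, Comm. Pure Appl. Math. 55 (2002).

\bibitem{GP} A. V. Gurevich and L. P. Pitaevskii, \emph{Nonstationary structure of a collisionless shock wave}, Sov. Phys. JETP 38 (1974).

\bibitem{Ha} P. Hartman, \emph{Differential equations with non-oscillatory eigenfunctions}, Duke Math. J. 15 (1948).

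\bibitem{HD} F. H\"ubner and B. Doyon, \emph{Existence and uniqueness of solutions to the generalized hydrodynamics equation}, arXiv:2411.04922.

\bibitem{IM} A. R. Its and V. B. Matveev, \emph{Schr\"odinger operators with finite-gap spectrum and $N$-soliton solutions of the Korteweg-de Vries equation}, Theoret. Math. Phys. 23 (1975).

\bibitem{JM} R. Johnson and J. Moser, \emph{The rotation number for almost periodic potentials}, Comm. Math. Phys. 84 (1982).

\bibitem{KV} R. Killip and M. Vi\c san, \emph{KdV is well-posed in $H^{-1}$}, Ann. of Math. 190 (2019).

\bibitem{Ko} S. Kotani, \emph{Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators}, in Stochastic Analysis (Katata/Kyoto, 1982), North-Holland, 1984.

\bibitem{Kr} S. N. Kruzhkov, \emph{First order quasilinear equations in several independent variables}, Mat. Sb. 81 (1970).

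\bibitem{KM} A. B. J. Kuijlaars and K. T.-R. McLaughlin, \emph{Generic behavior of the density of states in random matrix theory and equilibrium problems in the presence of real analytic external fields}, Comm. Pure Appl. Math. 53 (2000).

\bibitem{LL} P. D. Lax and C. D. Levermore, \emph{The small dispersion limit of the Korteweg-de Vries equation I, II, III}, Comm. Pure Appl. Math. 36 (1983).

\bibitem{MV} F. Merle and L. Vega, \emph{$L^2$ stability of solitons for KdV equation}, Int. Math. Res. Not. (2003).

\bibitem{MGK} R. M. Miura, C. S. Gardner and M. D. Kruskal, \emph{Korteweg-de Vries equation and generalizations. II}, J. Math. Phys. 9 (1968).

\bibitem{Si} J. Simon, \emph{Compact sets in the space $L^p(0,T;B)$}, Ann. Mat. Pura Appl. 146 (1987).

\bibitem{SY} M. Sodin and P. Yuditskii, \emph{Almost periodic Sturm-Liouville operators with Cantor homogeneous spectrum}, Comment. Math. Helv. 70 (1995).

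\bibitem{Ti} F.-R. Tian, \emph{Oscillations of the zero dispersion limit of the Korteweg-de Vries equation}, Comm. Pure Appl. Math. 46 (1993).

\bibitem{V85} S. Venakides, \emph{The zero dispersion limit of the Korteweg-de Vries equation for initial potentials with non-trivial reflection coefficient}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{V87} S. Venakides, \emph{The zero dispersion limit of the Korteweg-de Vries equation with periodic initial data}, Trans. Amer. Math. Soc. 301 (1987).

\bibitem{V90} S. Venakides, \emph{The Korteweg-de Vries equation with small dispersion: higher order Lax-Levermore theory}, Comm. Pure Appl. Math. 43 (1990).

\bibitem{W} G. B. Whitham, \emph{Non-linear dispersive waves}, Proc. Roy. Soc. London A 283 (1965).

\bibitem{ZK} N. J. Zabusky and M. D. Kruskal, \emph{Interaction of ``solitons'' in a collisionless plasma and the recurrence of initial states}, Phys. Rev. Lett. 15 (1965).

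\end{thebibliography}

\end{document}
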